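\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}
\title{The BGG theorem for scalar generalized Verma modules}
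\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify homomorphisms between scalar generalized Verma modules for all
parabolic subalgebras of complex semisimple Lie algebras and all infinitesimal
characters, including singular and non-integral ones. The weights of the
irreducible semi-invariants on the nilradical form a base of a root system, and
a non-zero homomorphism exists exactly when the two parameters are strongly
linked for this root system. This proves Matumoto's conjecture that all such
homomorphisms are compositions of elementary ones.

We also compute the root system in classical types and obtain regular and
singular BGG complexes of scalar generalized Verma modules.
\end{abstract}

\maketitle

\section{Introduction and description of the results}\label{s1}

A theorem of Verma and of Bernstein, Gelfand and Gelfand, see \cite{Ve,BGG},
determines all homomorphisms between Verma modules over a complex semisimple
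Lie algebra $\fg$: each of them factors into embeddings attached to reflections.
The same question for modules induced from a parabolic subalgebra $\fp$ is much
harder. Its most basic case concerns \emph{scalar} generalized Verma modules,
that is, those induced from one-dimensional modules. Homomorphisms between them
are the invariant differential operators between twisted line bundles on $G/P$.
Conformal powers of the Laplacian and Cayley's operator $\det(\partial_{ij})$
are examples.

Lepowsky constructed families of such homomorphisms in \cite{Le1} and proved in
\cite{Le2} that they are unique up to scalar. Boe settled the Hermitian symmetric
case in \cite{Bo}, and Matumoto settled the case of a maximal parabolic subalgebra
in \cite{Ma1}. Matumoto also showed that a homomorphism for a maximal parabolic
subalgebra of a Levi subalgebra gives rise to one for $\fg$, and called the latter
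\emph{elementary}. He conjectured that every non-zero homomorphism between scalar
generalized Verma modules is a composition of elementary ones, see \cite{Ma2}.
He confirmed this in \cite{Ma2} for a class of parabolic subalgebras when the
infinitesimal character is regular, and in \cite{Ma3} for $\mathfrak{gl}_n$.
As far as we know, the general case has remained open, even for regular
infinitesimal characters.

In this paper we prove the conjecture without any restrictions and put the answer
in a uniform shape. Let $f_1,\dots,f_r$ be the irreducible $P$-semi-invariant
polynomials on the nilradical of $\fp$, and let $-\beta_1,\dots,-\beta_r$ be their
weights. Theorem~\ref{thm:main} says that $\beta_1,\dots,\beta_r$ is a base of a
reduced root system $\Phi_\fp$, and that the classical theorem holds word for word
with respect to $\Phi_\fp$. Namely, in the $\rho$-shifted parameterization, a scalar
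module $M(\lambda)$ embeds into $M(\mu)$ if and only if one can get from $\mu$ to
$\lambda$ by steps
\begin{displaymath}
\eta\mapsto s_\beta\eta,\qquad\text{where }\beta\in\Phi_\fp^+
\text{ and }\langle\eta,\beta^\vee\rangle\in\Z_{>0}.
\end{displaymath}
Theorem~\ref{thm:elementary} identifies these steps with elementary homomorphisms.

Our strategy resembles the construction of singular BGG complexes by Mazorchuk
and Mr{\dj}en in \cite{MM}. They push the classical BGG picture through an exact
functor, translation to the wall, and discard the arrows that have become
isomorphisms, keeping track of them by coset representatives. A similar pattern appears here
twice. The first time, translation is replaced by a different functor: we
microlocalize differential operators and restrict them to a neighborhood of an ADE
configuration of curves in $T^*(G/P)$. There the operators unrelated to this
configuration become invertible, and the others are governed by Verma modules over
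a simply laced Lie algebra. The second time,
we factor a homomorphism in the regular block, symmetrically with respect to diagram
automorphisms, then move the factorization to the wall and remove the equalities.

The geometric tools come from the theory of symplectic singularities. The Weyl group
of $\Phi_\fp$ is the group introduced by Namikawa in \cite{Na2}. Reduction to Kleinian
singularities in codimension two is the method by which deformations and quantizations
are studied in \cite{Na1,Na2,Lo}, and quantized line bundles are treated in \cite{BPW}.
For ordinary Verma modules, a relative of our Proposition~\ref{prop:purity} is the
description of socles of cokernels of inclusions by the penultimate cell in \cite{KMM}.

Section~\ref{s2} fixes notation. Section~\ref{s3} contains the combinatorics of
diagram automorphisms, including the passage to singular weights. In Section~\ref{s4}
we describe $T^*(G/P)$ in codimension two and define $\Phi_\fp$. In Section~\ref{s5}
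we turn the existence of a homomorphism into a lifting problem and solve that problem.
The classification and the conjecture are proved in Section~\ref{s6}.
Section~\ref{s7} lists $\Phi_\fp$ in classical types, and Section~\ref{s8} gives the
application to BGG complexes.

\section{Setup}\label{s2}

The ground field is $\C$. Let $G$ be a connected and simply connected semisimple group
with Lie algebra $\fg$. Fix a Cartan, a Borel and a parabolic subalgebra
$\fh\subset\mathfrak{b}\subset\fp=\fl\oplus\fu$, where $\fl\supset\fh$ is the Levi factor
and $\fu$ is the nilradical. Let $P\subset G$ correspond to $\fp$. The Killing form gives
a form $(\cdot,\cdot)$ on $\fh^*$. We write
$\langle\eta,\beta^\vee\rangle=2(\eta,\beta)/(\beta,\beta)$ and
$s_\beta\eta=\eta-\langle\eta,\beta^\vee\rangle\beta$.

Let $\fa^*\subset\fh^*$ be the orthogonal complement of the roots of $\fl$. It is the
space of characters of $\fp$. Decompose the half-sum of positive roots as
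$\rho=\rho_\fl+\rho_\fu$. All our parameters are shifted: $\Delta(\eta)$ is the Verma
module with highest weight $\eta-\rho$, and
\begin{displaymath}
M(\mu)=U(\fg)\otimes_{U(\fp)}\C_{\mu-\rho_\fu},\qquad\mu\in\fa^*.
\end{displaymath}
Thus $M(\mu)$ is the quotient of $\Delta(\mu+\rho_\fl)$ by the sum of the submodules
$\Delta(s_\alpha(\mu+\rho_\fl))$, where $\alpha$ runs over the simple roots of $\fl$.
It is free of rank one over the enveloping algebra of the opposite nilradical, which is
a domain. Hence non-zero homomorphisms between scalar modules are injective.

Given a root system $R$ with positive roots $R^+$, we write $\eta'\uparrow_R\eta$, and
say that $\eta'$ is \emph{strongly linked} to $\eta$, if there is a possibly empty
sequence $\gamma_1,\dots,\gamma_m\in R^+$ such that
\begin{displaymath}
\eta'=s_{\gamma_m}\cdots s_{\gamma_1}\eta\qquad\text{and}\qquad
\langle s_{\gamma_{j-1}}\cdots s_{\gamma_1}\eta,\gamma_j^\vee\rangle\in\Z_{>0}
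\ \text{ for all }j.
\end{displaymath}

\begin{theorem}[\cite{Ve,BGG}]\label{thm:bgg}
Let $R$ be the root system of $\fg$. Then $\Hom_\fg(\Delta(\eta'),\Delta(\eta))\neq0$
if and only if $\eta'\uparrow_R\eta$.
\end{theorem}

By \cite{Ri}, the group $P$ has a dense orbit in $\fu$. Therefore the algebra
$\C[\fu]=S(\fg/\fp)$ contains, up to scalars, only finitely many irreducible
$P$-semi-invariants $f_1,\dots,f_r$. Their weights $-\beta_1,\dots,-\beta_r\in\fa^*$ are
linearly independent, and every semi-invariant is a scalar multiple of a monomial in the
$f_i$. Put $Q^+=\sum_i\Z_{\geq0}\beta_i$. For $\nu=\sum_ik_i\beta_i\in Q^+$, put
$f_\nu=\prod_if_i^{k_i}$. This is the unique semi-invariant of weight $-\nu$ up to scalar,
so it is homogeneous. If $\fp=\mathfrak{b}$, then the $f_i$ are linear and the $\beta_i$
are the simple roots.

If $\fm\supset\fl$ is a Levi subalgebra of $\fg$, not necessarily standard, then
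$\fp\cap\fm$ is parabolic in $\fm$. We have the scalar $\fm$-modules $M_\fm(\mu)$, defined
with the shift $\rho_{\fu\cap\fm}$. We call $\fm$ \emph{minimal} if its semisimple rank
exceeds that of $\fl$ by one. Following \cite{Ma1,Ma2}, a non-zero homomorphism
$M(\lambda)\to M(\mu)$ with $\lambda\neq\mu$ is \emph{elementary} if
$\Hom_\fm(M_\fm(\lambda),M_\fm(\mu))\neq0$ for some minimal $\fm$.

\section{Combinatorics of folding}\label{s3}

\subsection{Folded root systems}\label{s3.1}

In this section $R$ is an irreducible root system of type $A$, $D$ or $E$, with roots of
squared length $2$, and $\Gamma$ is a group of automorphisms of its Dynkin diagram.
An \emph{orthogonal orbit} is a $\Gamma$-orbit $\Omega\subset R^+$ which consists of
pairwise orthogonal roots. For such an orbit, set
\begin{displaymath}
\sigma_\Omega=\sum_{\gamma\in\Omega}\gamma,\qquad t_\Omega=\prod_{\gamma\in\Omega}s_\gamma.
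\end{displaymath}
The element $t_\Omega$ commutes with $\Gamma$. If $\eta$ is a $\Gamma$-invariant weight and
$\gamma\in\Omega$, then
\begin{equation}\label{eq:fold}
\langle\eta,\gamma^\vee\rangle=\langle\eta,\sigma_\Omega^\vee\rangle
\qquad\text{and}\qquad t_\Omega\eta=s_{\sigma_\Omega}\eta.
\end{equation}
We recall the usual folding construction.

\begin{lemma}\label{lem:fold}
The vectors $\pm\sigma_\Omega$ form a reduced root system $R_\Gamma$ in the space of
$\Gamma$-invariant weights. The sums of the $\Gamma$-orbits of simple roots form a base of
$R_\Gamma$.
\end{lemma}

\begin{proof}
An element of the Weyl group which commutes with $\Gamma$ takes orthogonal orbits to
orthogonal orbits, up to sign. By \eqref{eq:fold}, the set $R_\Gamma$ is therefore stable
under its reflections and has integral Cartan numbers. No element is twice another one,
since $(\sigma_\Omega,\sigma_\Omega)=2|\Omega|$ and $|\Omega|$ divides $6$.

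An orbit of simple roots is either orthogonal or is the middle edge in type $A_{2n}$.
In the latter case its sum is a $\Gamma$-invariant root. So all these sums lie in
$R_\Gamma$. They are linearly independent, and each $\sigma_\Omega$ is a non-negative
integral combination of them.
\end{proof}

\subsection{Chains in the regular block}\label{s3.2}

Let $\Psi\subset R$ be a $\Gamma$-stable root subsystem and $\Psi^+=\Psi\cap R^+$. Let
$W_\Psi$ be its Weyl group, with the Bruhat order $\leq$. We call $z\in W_\Psi$
\emph{symmetric} if it commutes with $\Gamma$. For symmetric $z$, we draw an arrow
$z\to t_\Omega z$ whenever $\Omega\subset\Psi^+$ is an orthogonal orbit with
$z^{-1}\Omega\subset\Psi^+$. The next lemma is a form of a result in \cite{Hul,Nan}.

\begin{lemma}\label{lem:chain}
If $v\leq w$ are symmetric, then there is a directed path from $v$ to $w$.
\end{lemma}

\begin{proof}
We use induction on the length of $w$, the case $w=e$ being clear. Let $w\neq e$ and choose
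a $\Gamma$-orbit $o$ of simple roots of $\Psi$ such that $w^{-1}o$ consists of negative roots.
Let $W_o$ be the corresponding parabolic subgroup and $w_o$ its longest element. Since
$\Gamma$ is transitive on $o$, the components of $o$ have type $A_1$ or $A_2$. Their highest
roots form an orthogonal orbit $\Omega_o$, and $w_o=t_{\Omega_o}$.

For symmetric $z$, all roots in $z^{-1}o$ have the same sign. Hence
$\{z,w_oz\}=\{z^-,z^+\}$, where $z^-$ is the shortest and $z^+$ is the longest element of
$W_oz$. There is an arrow $z^-\to z^+$. We have $w=w^+$, and $v^-\leq w^-$ by
\cite[Proposition~2.5.1]{BB}. By induction, there is a path from $v^-$ to $w^-$. If $v=v^-$,
we append the arrow $w^-\to w$.

If $v=v^+$, it suffices to show that an arrow $z\to y=t_\Omega z$ yields a path from $z^+$ to
$y^+$. If $\Omega$ lies in the span of $o$, then $z^+=y^+$. Otherwise no root of $\Omega$ lies
in this span. Then $w_o\Omega\subset\Psi^+$, and this orbit gives an arrow $w_oz\to w_oy$.
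So there is an arrow from $z^+$ to one of $y$ and $w_oy$, and at most one more arrow leads to
$y^+$.
\end{proof}

\subsection{Moving a chain to the wall}\label{s3.3}

A path as in Lemma~\ref{lem:chain} is a chain of inclusions of Verma modules in a regular
block. As in \cite[Section~4]{MM}, after translation to a wall the arrows inside cosets of
the stabilizer turn into equalities, and we remove them.

\begin{proposition}\label{prop:wall}
For $\Gamma$-invariant weights $\eta'$ and $\eta$, the following are equivalent:
\begin{enumerate}[$($a$)$]
\item\label{wall.1} $\eta'\uparrow_R\eta$.
\item\label{wall.2} $\eta'\uparrow_{R_\Gamma}\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:fold}, a step along $\sigma_\Omega$ is a sequence of steps along the roots in
$\Omega$. So \eqref{wall.2} implies \eqref{wall.1}.

Assume \eqref{wall.1}. Let $\Psi$ be the set of all $\gamma\in R$ with
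$\langle\eta,\gamma^\vee\rangle\in\Z$. It is a $\Gamma$-stable subsystem, and it contains all
roots used in a chain from $\eta$ to $\eta'$. The orbit $W_\Psi\eta$ has a unique
$\Psi^+$-dominant element $\delta$, which is therefore $\Gamma$-invariant. Its stabilizer
$W_\delta$ is a standard parabolic subgroup of $W_\Psi$. Write $\eta=v\delta$ and
$\eta'=w\delta$, where $v$ and $w$ are shortest in their $W_\delta$-cosets. By uniqueness of
shortest representatives, $v$ and $w$ are symmetric.

If $\gamma\in\Psi^+$ and $\langle z\delta,\gamma^\vee\rangle>0$, then $z^{-1}\gamma$ is
positive, so $z<s_\gamma z$. Hence \eqref{wall.1} shows that $v$ is below some element of
$wW_\delta$. By \cite[Proposition~2.5.1]{BB}, we get $v\leq w$. Lemma~\ref{lem:chain} gives a
path
\begin{displaymath}
v=z_0\to z_1\to\dots\to z_m=w,\qquad z_j=t_{\Omega_j}z_{j-1}.
\end{displaymath}
The weights $z_j\delta$ are $\Gamma$-invariant. By \eqref{eq:fold}, we have
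$z_j\delta=z_{j-1}\delta-n_j\sigma_{\Omega_j}$, where
\begin{displaymath}
n_j=\langle z_{j-1}\delta,\sigma_{\Omega_j}^\vee\rangle
=\langle\delta,(z_{j-1}^{-1}\gamma)^\vee\rangle\in\Z_{\geq0}\qquad(\gamma\in\Omega_j).
\end{displaymath}
The steps with $n_j=0$ are equalities. Removing them, we obtain \eqref{wall.2}.
\end{proof}

\section{Geometry of the cotangent bundle}\label{s4}

\subsection{The affinization}\label{s4.1}

Let $Y=T^*(G/P)=G\times_P\fu$. The moment map $Y\to\fg$ is projective and generically finite
onto the closure of a nilpotent orbit. Let $Y\overset{\pi}{\to}X\to\fg$ be its Stein
factorization. Then $X$ is a normal affine variety and $\pi$ is projective and birational.
We need three standard properties.
\begin{itemize}
\item The variety $X$ has finitely many $G$-orbits, all of even codimension. Indeed, it is
finite over a nilpotent orbit closure.
\item We have $R^i\pi_*\cO_Y=0$ for $i>0$, the variety $X$ is Cohen--Macaulay, and $\pi$ is an
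isomorphism over the smooth locus. These follow from the triviality of the canonical bundle of
$Y$ and the Grauert--Riemenschneider theorem.
\item The map $\pi$ is semismall, see \cite{BM}: the preimage of an orbit of codimension $2k$
has codimension at least $k$.
\end{itemize}
Let $X^\circ\subset X$ be the open union of the orbits of codimension at most two. Its
complement has codimension at least four, and the complement of $\pi^{-1}(X^\circ)$ in $Y$ has
codimension at least two. Let $\Sigma$ be a set of representatives of those orbits in $X^\circ$
along which $X$ is singular.

For a character $\nu$ of $P$, denote by $\cL(\nu)$ the line bundle $G\times_P\C_\nu$ on $G/P$,
and also its pullback to $Y$. Extend $\nu\mapsto c_1(\cL(\nu))$ to a linear map
\begin{displaymath}
c\colon\fa^*\to H^2(G/P,\C)=H^2(Y,\C).
\end{displaymath}
The $G$-stable prime divisors in $Y$ are $E_i=G\times_P\{f_i=0\}$. For
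$\nu=\sum_ik_i\beta_i\in Q^+$, the polynomial $f_\nu$ defines a $G$-invariant section of
$\cL(\nu)$ on $Y$ with divisor $\sum_ik_iE_i$. We denote this section by $f_\nu$ as well.

\subsection{Orbits of codimension two}\label{s4.2}

From now on we use the analytic topology. For a non-trivial finite subgroup
$K\subset\mathrm{SL}_2(\C)$, let $S_K$ be the minimal resolution of $\C^2/K$, with its standard
symplectic form. The following local description is well known, cf.\ \cite[Section~1]{Na1}.

\begin{lemma}\label{lem:local}
For $x\in\Sigma$, there are $K$, $d$ and an isomorphism of germs
$(X,x)\cong(\C^2/K\times\C^{2d},0)$ which lifts to a symplectic isomorphism between $Y$ and
$S_K\times\C^{2d}$ over these germs.
\end{lemma}

\begin{proof}
The variety $X$ has Gorenstein canonical singularities and $\pi$ is crepant. At a general point
of a component of the singular locus of codimension two, such a variety is the product of a
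Kleinian singularity and a smooth germ, see \cite{Re}. There a crepant resolution is given by
the minimal resolution of the first factor. By homogeneity, this holds at $x$.

The symplectic form pulls back to a $K$-invariant form on $(\C^2\times\C^{2d},0)$ outside
codimension two, and extends to a symplectic form on the whole germ. By the equivariant Darboux
theorem, we may assume that it is constant. The two factors are then orthogonal, and linear
changes of coordinates in each of them make the form standard.
\end{proof}

In particular, $\pi^{-1}(x)$ is a union of projective lines whose dual graph is the Dynkin
diagram of a simple Lie algebra $\fg_x$ of type $A$, $D$ or $E$. Let $\fh_x$ be a Cartan
subalgebra of $\fg_x$ and $R_x$ the root system. Label the lines as $C_\alpha$, where $\alpha$
runs over the simple roots of $R_x$. The stabilizer $G_x$ permutes the lines through a group
$\Gamma_x$ of diagram automorphisms. Define a linear map
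\begin{equation}\label{eq:rx}
r_x\colon\fa^*\to\fh_x^*,\qquad\langle r_x\mu,\alpha^\vee\rangle=-\,c(\mu)\cdot C_\alpha.
\end{equation}
Since $G$ is connected, it acts trivially on $H^2(Y,\C)$. So all weights $r_x\mu$ are
$\Gamma_x$-invariant.

\begin{example}\label{ex:borel}
Let $\fg$ be simple and simply laced, and let $\fp=\mathfrak{b}$. Then $X$ is the nilpotent cone
and $\Sigma$ consists of one subregular element $x$. By the results of Brieskorn, Steinberg and
Tits, see \cite{Sl}, we have $\fg_x=\fg$, and $C_\alpha$ is a line of type $\alpha$ in the flag
variety. The degree of $\cL(\nu)$ on this line is $-\langle\nu,\alpha^\vee\rangle$. Hence $r_x$
is the identity.
\end{example}

\begin{lemma}\label{lem:divisors}
The indices $i\in\{1,\dots,r\}$ are in bijection with the pairs $(x,o)$, where $x\in\Sigma$ and
$o$ is a $\Gamma_x$-orbit of simple roots of $R_x$. If $i$ corresponds to $(x,o)$, then:
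\begin{enumerate}[$($a$)$]
\item\label{div.1} In the model of Lemma~\ref{lem:local}, the divisor $E_i$ is
$\sum_{\alpha\in o}C_\alpha\times\C^{2d}$. It does not meet $\pi^{-1}(y)$ for
$y\in\Sigma\setminus\{x\}$.
\item\label{div.2} We have $r_x\beta_i=\sum_{\alpha\in o}\alpha$, and $r_y\beta_i=0$ for
$y\in\Sigma\setminus\{x\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By semismallness, the generic point of $E_i$ lies over $X^\circ$. It does not lie over the smooth
locus, since $X$ has no orbit of codimension one. So it lies over $Gx$ for a unique $x\in\Sigma$.
Now $\pi^{-1}(Gx)=G\times_{G_x}\pi^{-1}(x)$ has pure codimension one, and its irreducible
components correspond to the $\Gamma_x$-orbits of lines. This gives the bijection and
claim~\eqref{div.1}. Claim~\eqref{div.2} follows, because $c(\beta_i)=[E_i]$ and the intersection
matrix of the curves $C_\alpha$ on $S_K$ is minus the Cartan matrix.
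\end{proof}

\subsection{The root system $\Phi_\fp$}\label{s4.3}

By Lemma~\ref{lem:divisors}, the maps $r_x$ combine into an isomorphism
\begin{equation}\label{eq:iso}
\bigoplus_{i=1}^r\C\beta_i\overset{\sim}{\longrightarrow}
\bigoplus_{x\in\Sigma}(\fh_x^*)^{\Gamma_x}.
\end{equation}
Define $\Phi_\fp\subset\fa^*$ as the preimage, under \eqref{eq:iso}, of the union of the folded
root systems $(R_x)_{\Gamma_x}$. By Lemma~\ref{lem:fold}, it is an abstract reduced root system
with base $\beta_1,\dots,\beta_r$. For $\beta$ in the component indexed by $x$, we extend its
coroot to $\fa^*$ by
\begin{displaymath}
\beta^*(\mu)=\langle r_x\mu,(r_x\beta)^\vee\rangle.
\end{displaymath}
We will see in Theorem~\ref{thm:main} that this is the coroot given by the Killing form.

\section{Lifting of symbols}\label{s5}

\subsection{Quantizations}\label{s5.1}

A \emph{quantization} of a holomorphic symplectic manifold $V$ is a sheaf $\cQ$ of
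$\C[[\hbar]]$-algebras with an identification $\cQ/\hbar\cQ=\cO_V$, subject to the following
condition. Locally, $\cQ$ is $\cO_V[[\hbar]]$ with a product given by bidifferential operators,
and $[a,b]\equiv\hbar\{a,b\}$ modulo $\hbar^2$. Isomorphisms of quantizations are required to be
the identity modulo $\hbar$.

Let $\cD$ be a sheaf of twisted differential operators on a smooth variety $N$. Its class
$[\cD]\in H^2(N,\C)$ is normalized so that operators on a line bundle $L$ have class $c_1(L)$.
The \emph{microlocalization} of $\cD$ is the following quantization of $T^*N$. Over a chart of $N$
with coordinates $z_j$ on which $\cD$ is trivialized, put $\xi_j=\hbar\,\partial/\partial z_j$ and
take $\cO[[\hbar]]$ with the product
\begin{displaymath}
a*b=\sum_{\mathbf{k}}\frac{\hbar^{|\mathbf{k}|}}{\mathbf{k}!}\,
\partial_\xi^{\mathbf{k}}a\;\partial_z^{\mathbf{k}}b.
\end{displaymath}
The charts are glued by the usual transformation rules for total symbols. These are series in
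$\hbar$ of differential operators, and they are homogeneous if $\deg\xi_j=\deg\hbar=1$.

We will use the following known facts.

\begin{proposition}\label{prop:period}
Each quantization of $V$ has a period in $H^2(V,\C)[[\hbar]]$, which is compatible with symplectic
open embeddings and has the following properties.
\begin{enumerate}[$($a$)$]
\item\label{per.1} If $H^1(V,\cO_V)=H^2(V,\cO_V)=0$, then quantizations with equal periods are
isomorphic.
\item\label{per.2} The period of the microlocalization of $\cD$ is the pullback of
$\kappa\hbar\left([\cD]-\frac12c_1(\omega_N)\right)$. Here $\omega_N$ is the canonical bundle, and
$\kappa$ is a non-zero constant which depends only on conventions.
\end{enumerate}
\end{proposition}

For claim~\eqref{per.1}, see \cite{NT}, and \cite[Theorem~1.8]{BK} for the algebraic version. For
claim~\eqref{per.2}, see \cite[Subsection~4.1]{BPW}. The period is constructed from formal
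neighborhoods of points, so it is the same in the algebraic and in the analytic setting.

\subsection{Homomorphisms as lifts}\label{s5.2}

For $\mu\in\fa^*$, let $\cD_\mu$ be the homogeneous sheaf of twisted differential operators on $G/P$
of class $c(\rho_\fu-\mu)$. Since $\omega_{G/P}=\cL(2\rho_\fu)$, its microlocalization $\cQ_\mu$ has
period $-\kappa\hbar\,c(\mu)$.

Let $\lambda\in\fa^*$ be such that $\nu=\mu-\lambda$ is a character of $P$. This is automatic if
$\Hom_\fg(M(\lambda),M(\mu))\neq0$. The sheaf $\cL(\nu)\otimes\cD_\mu$ is the homogeneous bundle with
fiber $M(\mu)\otimes\C_{\rho_\fu-\lambda}$, and the filtration by order corresponds to the PBW
filtration. This gives the classical identification
\begin{equation}\label{eq:operators}
\Hom_\fg(M(\lambda),M(\mu))=\big(M(\mu)\otimes\C_{\rho_\fu-\lambda}\big)^P
=H^0\big(G/P,\cL(\nu)\otimes\cD_\mu\big)^G.
\end{equation}
Put $\cB=\cL(\nu)\otimes\cQ_\mu$, where the tensor product is over the functions on $G/P$. This is a
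$G$-equivariant locally free right $\cQ_\mu$-module of rank one on $Y$, and $\cB/\hbar\cB=\cL(\nu)$.
The uniqueness statement in the next lemma is due to Lepowsky, see \cite{Le2}.

\begin{lemma}\label{lem:lift}
Let $\lambda,\mu\in\fa^*$ and $\nu=\mu-\lambda$.
\begin{enumerate}[$($a$)$]
\item\label{lift.1} If $\Hom_\fg(M(\lambda),M(\mu))$ is non-zero, then it is one-dimensional and
$\nu\in Q^+$.
\item\label{lift.2} If $\nu\in Q^+$, then this space is non-zero if and only if $f_\nu$ lifts to a
global section of $\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
The principal symbol of a non-zero operator in \eqref{eq:operators} is a non-zero element of
$(\C[\fu]\otimes\C_\nu)^P$. So $\nu\in Q^+$, the symbol is a multiple of $f_\nu$, and the order is
$m=\deg f_\nu$. The difference of two such operators with the same symbol has order less than $m$,
and hence is zero. This proves claim~\eqref{lift.1}.

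If $A$ is an operator with symbol $f_\nu$, then $\hbar^mA$ is a section of $\cB$ lifting $f_\nu$.
Conversely, let $b$ be any lift. In a chart, write $b=\sum_j\hbar^jb_j(z,\xi)$, where each $b_j$ is
entire in $\xi$. Replace $b_j$ by the part of degree $m-j$ of its Taylor series in $\xi$. The gluing
maps are homogeneous, so the result is again a global lift of $f_\nu$. It has the form $\hbar^mA$,
where $A$ is a global section of $\cL(\nu)\otimes\cD_\mu$ of order $m$ with symbol $f_\nu$.

Global sections of order at most $m$ form a finite-dimensional $G$-module, and the symbol map is
equivariant. By complete reducibility, $A$ can be chosen to be $G$-invariant. Now
claim~\eqref{lift.2} follows from \eqref{eq:operators}.
\end{proof}

\subsection{Reduction to codimension two}\label{s5.3}

For the rest of this section, assume that $\nu=\mu-\lambda\in Q^+$. We say that $f_\nu$ is
\emph{liftable at} $x\in X$ if it lifts to a section of $\cB$ on some neighborhood of $\pi^{-1}(x)$.

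\begin{proposition}\label{prop:purity}
The section $f_\nu$ lifts to a global section of $\cB$ if and only if it is liftable at every
$x\in\Sigma$.
\end{proposition}

\begin{proof}
Only sufficiency needs a proof. At smooth points of $X$ the fiber is a point, so liftability is
automatic. By equivariance, $f_\nu$ is therefore liftable at all points of $X^\circ$.

Let $\cM_n$ be the restriction of $\pi_*(\cB/\hbar^n\cB)$ to $X^\circ$. The quotient of a section of
$\cM_1$ by $f_\nu$ is holomorphic on the open orbit. As $X$ is normal, it extends over the orbits of
codimension two. Thus $\cM_1=\cO_{X^\circ}f_\nu$. We claim that the sequence
\begin{equation}\label{eq:ses}
0\longrightarrow\cO_{X^\circ}f_\nu\overset{\hbar^n}{\longrightarrow}\cM_{n+1}
\longrightarrow\cM_n\longrightarrow0
\end{equation}
is exact. Left exactness is clear. Let $U\subset X^\circ$ be a Stein open set such that $f_\nu$ has a
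lift $b$ on $\pi^{-1}(U)$. Since $H^1(\pi^{-1}(U),\cO_Y)=0$, each $g\in\cO_X(U)$ lifts to a section
$\tilde g$ of $\cQ_\mu$ on $\pi^{-1}(U)$. A non-zero section of $\cM_n$ on $U$ has a leading term
$\hbar^jgf_\nu$, which we can remove by subtracting $\hbar^jb\tilde g$. Repeating this, we see that the
section comes from a section of $\cB$. This proves the claim.

The space $X$ is Stein and Cohen--Macaulay, and $X\setminus X^\circ$ has codimension at least three.
By Scheja's extension theorem, see \cite{Sch}, we get $H^1(X^\circ,\cO)=H^1(X,\cO)=0$. By
\eqref{eq:ses}, we can now lift $f_\nu$ order by order to a section of $\cB$ on $\pi^{-1}(X^\circ)$.
In each chart, the coefficients of this section are holomorphic functions defined outside codimension
two. They extend by Hartogs' theorem, and the extensions still satisfy the gluing conditions.
\end{proof}

\subsection{Comparison with Verma modules}\label{s5.4}

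It remains to solve the local problem. We do this by recognizing it inside the cotangent bundle of a
full flag variety, where Theorem~\ref{thm:bgg} provides the answer.

\begin{proposition}\label{prop:compare}
For $x\in\Sigma$, the following are equivalent:
\begin{enumerate}[$($a$)$]
\item\label{comp.1} The section $f_\nu$ is liftable at $x$.
\item\label{comp.2} We have $r_x\lambda\uparrow_{R_x}r_x\mu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply all the constructions above to $\fg_x$, its Borel subalgebra, and the weights
$\lambda'=r_x\lambda$ and $\mu'=r_x\mu$. We mark the resulting objects by a prime. By
Lemma~\ref{lem:divisors}, we have $\nu'=r_x\nu=\sum_\alpha k_\alpha\alpha$ with all
$k_\alpha\in\Z_{\geq0}$. By Example~\ref{ex:borel}, the set $\Sigma'$ is a single point $x'$.
Theorem~\ref{thm:bgg}, Lemma~\ref{lem:lift} and Proposition~\ref{prop:purity} show that
\eqref{comp.2} holds if and only if $f'_{\nu'}$ is liftable at $x'$. So we have to identify the
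lifting problems at $x$ and at $x'$.

{\bf Step~1: the manifolds.} Replacing $G/P$ by $G/P\times\C^a$, and $\cD_\mu$ by its external product
with the differential operators on $\C^a$, does not affect liftability. Indeed, in product charts the
gluing maps do not involve the $2a$ new variables. So a lift may be extended as a constant in these
variables, or restricted by setting them to zero. The same applies to $Y'$. We may thus assume that
$Y$ and $Y'$ have the same dimension.

By Lemma~\ref{lem:local}, neighborhoods of the two fibers are then symplectically isomorphic to
$V=S\times U$. Here $S\subset S_K$ is the part over the image of an arbitrarily small ball in $\C^2$,
and $U$ is an arbitrarily small ball in $\C^{2d}$. Condition~\eqref{comp.2} is invariant under diagram
automorphisms, so we may assume that the isomorphism matches $C_\alpha$ with $C'_\alpha$. The manifold
$V$ retracts onto $\bigcup_\alpha C_\alpha$. It resolves a Stein space with rational singularities, so
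$H^i(V,\cO_V)=0$ for $i>0$.

{\bf Step~2: the algebras.} By \eqref{eq:rx} and Example~\ref{ex:borel}, the classes $c(\mu)$ and
$c'(\mu')$ have the same degree on each $C_\alpha$. Hence they agree on $V$. By
Proposition~\ref{prop:period}, the restrictions of $\cQ_\mu$ and $\cQ'_{\mu'}$ to $V$ are isomorphic.
We identify them and write $\cQ$ for both.

{\bf Step~3: the modules.} By Lemma~\ref{lem:divisors}, the sections $f_\nu$ and $f'_{\nu'}$ have the
same divisor $\sum_\alpha k_\alpha(C_\alpha\times U)$ on $V$. So there is an isomorphism
$\cB/\hbar\cB\cong\cB'/\hbar\cB'$ on $V$ which takes $f_\nu$ to $f'_{\nu'}$. The sheaf
$\mathcal{H}om_\cQ(\cB,\cB')$ is $\hbar$-adically complete, and its successive quotients are isomorphic
to $\cO_V$. Since $H^1(V,\cO_V)=0$, our isomorphism lifts to a homomorphism $\cB\to\cB'$ on $V$. The
lift is invertible, because it is invertible modulo $\hbar$. It matches lifts of $f_\nu$ with lifts of
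$f'_{\nu'}$.
\end{proof}

\section{Homomorphisms between scalar modules}\label{s6}

\subsection{The classification}\label{s6.1}

Combining Lemma~\ref{lem:lift} with Propositions~\ref{prop:purity}, \ref{prop:compare} and
\ref{prop:wall}, we obtain the following criterion.

\begin{corollary}\label{cor:criterion}
We have $\Hom_\fg(M(\lambda),M(\mu))\neq0$ if and only if $\mu-\lambda\in Q^+$ and, for each
$x\in\Sigma$, the weight $r_x\lambda$ is strongly linked to $r_x\mu$ with respect to
$(R_x)_{\Gamma_x}$.
\end{corollary}

The final form of the answer does not refer to the geometry of $X$.

\begin{theorem}\label{thm:main}
Let $\fp$ be any parabolic subalgebra of $\fg$.
\begin{enumerate}[$($a$)$]
\item\label{main.1} With respect to the Killing form, $\Phi_\fp$ is a reduced root system with base
$\beta_1,\dots,\beta_r$. In particular, it is determined by the weights of the irreducible
semi-invariants on $\fu$.
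\item\label{main.2} For all $\lambda,\mu\in\fa^*$, we have
\begin{displaymath}
\dim\Hom_\fg(M(\lambda),M(\mu))=
\begin{cases}1,&\text{if }\lambda\uparrow_{\Phi_\fp}\mu;\\0,&\text{otherwise.}\end{cases}
\end{displaymath}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\beta\in\Phi_\fp^+$ lie in the component indexed by $x$, and suppose that
$n=\beta^*(\mu)\in\Z_{>0}$. Then $n\beta\in Q^+$. We have $r_x(\mu-n\beta)=s_{r_x\beta}(r_x\mu)$, and
$r_y(\mu-n\beta)=r_y\mu$ for $y\neq x$. Corollary~\ref{cor:criterion} gives an embedding
\begin{equation}\label{eq:step}
M(\mu-n\beta)\hookrightarrow M(\mu).
\end{equation}
The Casimir element acts on $M(\mu)$ by $(\mu,\mu)$ plus a constant. Applying this to \eqref{eq:step}
with $n=1$, we see that $\beta^*(\mu)=1$ implies $\langle\mu,\beta^\vee\rangle=1$. Hence the linear
forms $\beta^*$ and $\langle\cdot,\beta^\vee\rangle$ on $\fa^*$ are equal. Together with
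Subsection~\ref{s4.3}, this proves claim~\eqref{main.1}.

If $\lambda\uparrow_{\Phi_\fp}\mu$, then a composition of embeddings \eqref{eq:step} maps $M(\lambda)$
into $M(\mu)$. Conversely, suppose that there is a non-zero homomorphism. For each $x\in\Sigma$,
Corollary~\ref{cor:criterion} gives a chain from $r_x\mu$ to $r_x\lambda$ along roots of
$(R_x)_{\Gamma_x}$. Replace these roots by their preimages under \eqref{eq:iso}, and apply the chains to
$\mu$ one after another. Steps in one component do not change the values of the coroots of the other
components. So we obtain a weight $\lambda'\uparrow_{\Phi_\fp}\mu$ with $r_x\lambda'=r_x\lambda$ for all
$x$. Both $\mu-\lambda$ and $\mu-\lambda'$ lie in $Q^+$, and \eqref{eq:iso} is injective. Therefore
$\lambda'=\lambda$. The dimension is given by Lemma~\ref{lem:lift}.
\end{proof}

\subsection{Elementary homomorphisms}\label{s6.2}

To relate the embeddings \eqref{eq:step} to Levi subalgebras, we use Soergel's theorem, as Matumoto
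does in his construction of elementary homomorphisms in \cite{Ma1}. By \cite[Theorem~11]{So}, a block of
the BGG category $\cO$ depends only on the integral Weyl group, as a Coxeter group, and on the
stabilizer of the dominant weight. The equivalences respect the parameterization of Verma modules.

Let $\nu\in\fa^*$ be a non-zero element of the root lattice, and let $\nu^\perp$ be its orthogonal
complement in $\fa^*$. Let $\fm_\nu\supset\fl$ be the Levi subalgebra whose roots are those orthogonal
to $\nu^\perp$. It is either $\fl$ or minimal, and all minimal Levi subalgebras arise in this way. Put
$H_\nu=\frac12\nu+\nu^\perp$. A \emph{very general} point of $H_\nu$ is one outside a countable union of
proper affine subspaces.

\begin{lemma}\label{lem:generic}
Let $\fm=\fm_\nu$. The condition $\Hom_\fm(M_\fm(\mu-\nu),M_\fm(\mu))\neq0$ does not depend on
$\mu\in H_\nu$. For very general $\mu\in H_\nu$, it is equivalent to
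$\Hom_\fg(M(\mu-\nu),M(\mu))\neq0$.
\end{lemma}

\begin{proof}
Elements of $\nu^\perp$ are characters of $\fm$, and tensoring with them proves the first claim.

If a root $\alpha$ of $\fg$ is not a root of $\fm$, then $\alpha^\vee$ is not constant on $H_\nu$. So,
for very general $\mu$, the weight $\mu+\rho_\fl$ has the same integral root system for $\fg$ and for
$\fm$. If $\mu-\nu+\rho_\fl$ is not in its orbit under the integral Weyl group, both spaces vanish.
Otherwise, Soergel's theorem gives an equivalence of the two blocks which matches Verma modules with
equal parameters. It also matches the scalar modules, because these are the quotients of Verma modules
described in Section~\ref{s2}. The second claim follows.
\end{proof}

For minimal $\fm$, Theorem~\ref{thm:main} applies to $[\fm,\fm]$ and gives a root system
$\Phi_{\fp\cap\fm}\subset\fa^*$ of rank at most one.

\begin{theorem}\label{thm:elementary}
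Let $\fp$ be any parabolic subalgebra of $\fg$.
\begin{enumerate}[$($a$)$]
\item\label{el.1} The set $\Phi_\fp^+$ is the union of the sets $\Phi_{\fp\cap\fm}^+$ over all minimal
$\fm$.
\item\label{el.2} For $\lambda\neq\mu$, every non-zero homomorphism $M(\lambda)\to M(\mu)$ is a
composition of elementary homomorphisms.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\nu$ as above, $\fm=\fm_\nu$ and a very general $\mu\in H_\nu$. A root of $\Phi_\fp$ which is not
proportional to $\nu$ is not integral for $\mu$, so it cannot occur in a chain starting at $\mu$. By
Theorem~\ref{thm:main}, the module $M(\mu-\nu)$ embeds into $M(\mu)$ if and only if $\nu$ is a positive
integral multiple of a root in $\Phi_\fp^+$. Likewise, $M_\fm(\mu-\nu)$ embeds into $M_\fm(\mu)$ if and
only if $\fm\neq\fl$ and $\nu$ is a positive integral multiple of a root in $\Phi_{\fp\cap\fm}^+$.

By Lemma~\ref{lem:generic}, these two conditions on $\nu$ are equivalent. On each line, each of the two
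systems has at most one positive root. This gives claim~\eqref{el.1}.

By claim~\eqref{el.1} and Theorem~\ref{thm:main} for $\fm$, all embeddings \eqref{eq:step} are
elementary. By Theorem~\ref{thm:main} for $\fg$, a non-zero homomorphism $M(\lambda)\to M(\mu)$ is a
scalar multiple of a composition of such embeddings. Absorbing the scalar into one factor, we get
claim~\eqref{el.2}.
\end{proof}

Claim~\eqref{el.2} is Matumoto's conjecture. By claim~\eqref{el.1}, the system $\Phi_\fp$ can be read
off, in all types, from the classification for maximal parabolic subalgebras in \cite{Ma1}.

\section{The root systems in classical types}\label{s7}

Let $\fg$ be $\mathfrak{gl}_n$, $\mathfrak{so}_n$ or $\mathfrak{sp}_n$. Then $\fl$ is the product of
$\mathfrak{gl}_{k_1}\times\dots\times\mathfrak{gl}_{k_s}$ with, respectively, zero, $\mathfrak{so}_m$ or
$\mathfrak{sp}_m$. We count $\mathfrak{so}_2$ as $\mathfrak{gl}_1$, so $m\neq2$ in the orthogonal case.
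Let $d_i\in\fa^*$ be the trace on the $i$-th factor, and let $n_k$ be the number of $i$ with $k_i=k$.

\begin{proposition}\label{prop:classical}
The system $\Phi_\fp$ is the direct sum, over all $k$ with $n_k>0$, of the root systems in the table
below. Each is realized in the standard way in the coordinates $d_i$ with $k_i=k$.
\end{proposition}

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|l|c|l|}
\hline
$\fg$&Condition&Type&Semi-invariant for the line $\C d_i$\\ \hline
$\mathfrak{gl}_n$&&$A_{n_k-1}$&\\ \hline
$\mathfrak{so}_n$&$k<m$&$C_{n_k}$&$\det(AA^t)$\\
&$k\geq m$, $k-m$ even&$B_{n_k}$&
$\Pf\left(\begin{smallmatrix}T&A\\-A^t&0\end{smallmatrix}\right)$\\
&$k>m$, $k-m$ odd&$D_{n_k}$&none\\ \hline
$\mathfrak{sp}_n$&$k>m$&$C_{n_k}$&
$\det\left(\begin{smallmatrix}T&A\\A^t&0\end{smallmatrix}\right)$\\
&$k\leq m$, $k$ even&$B_{n_k}$&$\Pf(AJA^t)$\\
&$k<m$, $k$ odd&$D_{n_k}$&none\\ \hline
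\end{tabular}
\end{center}

\begin{proof}
We apply Theorem~\ref{thm:elementary}\eqref{el.1}. Suppose first that $\fm$ merges two factors into
$\mathfrak{gl}_{k_i+k_j}$. Then $\fu\cap\fm$ is the space of $k_i\times k_j$ matrices. It has a
non-constant semi-invariant only if $k_i=k_j$, and then the irreducible one is the determinant. This
gives the roots $d_i-d_j$ and, outside type $A$, also $d_i+d_j$.

Otherwise, $\fm$ merges a factor $\mathfrak{gl}_k$, with trace $d_i$, and the last factor. Then
$\fu\cap\fm$ consists of pairs $(A,T)$, where $A$ is a $k\times m$ matrix and $T$ is a $k\times k$ matrix,
skew-symmetric for $\mathfrak{so}_n$ and symmetric for $\mathfrak{sp}_n$. The unipotent radical fixes $A$
and adds to $T$ an arbitrary matrix of the form $A'A^t\mp A(A')^t$. Hence the polynomials in the table,
where $J$ is the matrix of the symplectic form, are non-zero semi-invariants.

Here there is at most one irreducible semi-invariant, and its weight lies in $\Z d_i$. The Pfaffians
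have weight $-d_i$, so they are irreducible. The determinants have weight $-2d_i$, so they are
irreducible unless they are squares. The first one specializes to a quadratic form of rank
$m-k+1\geq2$, and the second one to a product of $k-m$ distinct variables. So neither is a square.

In the two remaining cases, a general pair is fixed by a one-parameter subgroup on which $d_i$ is
non-trivial, and this excludes non-constant semi-invariants. For $\mathfrak{so}_n$, we move $T$ to a
complement of the image of $A$, where it has corank one, and scale the remaining line. For
$\mathfrak{sp}_n$, we move $T$ to zero and scale the kernel of $AJA^t$, compensating by an element of
$\mathrm{Sp}_m$.
\end{proof}

\begin{example}
Write $M(t_1,t_2)$ for $M(t_1d_1+t_2d_2)$. For $\fg=\mathfrak{sp}_8$ and
$\fl=\mathfrak{gl}_2\times\mathfrak{gl}_2$, we get type $C_2$. The scalar modules which embed into the
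singular module $M(1,1)$ form the chain
\begin{displaymath}
M(-1,-1)\subset M(-1,1)\subset M(1,-1)\subset M(1,1).
\end{displaymath}
For $\fg=\mathfrak{sp}_6$ and $\fl=\mathfrak{gl}_1\times\mathfrak{gl}_1\times\mathfrak{sp}_2$, we get
$\Phi_\fp^+=\{d_1\pm d_2\}$. If $t_2\neq0$, there is no non-zero homomorphism between $M(t_1,t_2)$ and
$M(t_1,-t_2)$, although these modules have the same infinitesimal character.
\end{example}

\section{BGG complexes of scalar modules}\label{s8}

Let $\fg_\fp$ be a reductive Lie algebra with weight space $\fa^*$ and root system $\Phi_\fp$. Denote its
Verma modules, in the shifted parameterization, by $\Delta_\fp(\mu)$.

\begin{corollary}\label{cor:equivalence}
The assignment $\Delta_\fp(\mu)\mapsto M(\mu)$ extends to a $\C$-linear equivalence between the full
subcategory of Verma modules over $\fg_\fp$ and the full subcategory of scalar generalized Verma modules
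for $(\fg,\fp)$.
\end{corollary}

\begin{proof}
Every weight is strongly linked, for $\Phi_\fp$, to the unique dominant weight $\delta$ in its orbit
under the integral Weyl group. So we may regard all $M(\mu)$ with $\mu$ in this orbit as submodules of
$M(\delta)$. By Theorem~\ref{thm:main}, we have $M(\lambda)\subset M(\mu)$ exactly when
$\lambda\uparrow_{\Phi_\fp}\mu$, and all homomorphisms are multiples of inclusions. The same description
holds for the modules $\Delta_\fp(\mu)$. Sending inclusions to inclusions gives the equivalence.
\end{proof}

Consequently, every complex of finite direct sums of Verma modules over $\fg_\fp$ gives a complex of
invariant differential operators between sums of twisted line bundles on $G/P$. In particular, this
applies to the complexes constructed in \cite[Section~4]{MM}.

Let $\delta\in\fa^*$ be dominant and integral for $\Phi_\fp$, and possibly singular. In the Weyl group of
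$\Phi_\fp$, with length function $l$, consider the poset of longest representatives of the cosets modulo
the stabilizer of $\delta$. For $w$ in this poset, let $I_w^i$ be the set of its elements $v\geq w$ such
that $l(v)=l(w)+i$ and the M\"obius function of the poset does not vanish at $(w,v)$.

\begin{corollary}\label{cor:complex}
There is a complex
\begin{displaymath}
\dots\to\bigoplus_{v\in I_w^2}M(v\delta)\to\bigoplus_{v\in I_w^1}M(v\delta)\to M(w\delta)\to0
\end{displaymath}
in which the component $M(v'\delta)\to M(v\delta)$, for $v\in I_w^i$ and $v'\in I_w^{i+1}$, is non-zero
exactly when $v<v'$.
\end{corollary}

For $\fp=\mathfrak{b}$, the paper \cite{MM} determines when these complexes resolve simple modules.
Corollary~\ref{cor:equivalence} says nothing about kernels and cokernels, and we make no claim about
exactness for other $\fp$.

\end{document}
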